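\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Kb}{\overline K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\bN}{\mathbf N}
\newcommand{\F}{\mathrm F}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
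\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{The Zilber--Pink conjecture modulo $p$ via $\delta$-flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf ABSTRACT.}
Let $X\to S$ be a smooth projective family over a number field, with $\Q$-simple monodromy algebra and generically immersive period map. The Zilber--Pink conjecture predicts that the atypical points of $S$ are not Zariski dense. We prove this modulo $p$, for motivated cycles and for a set of primes $p$ of positive density: the special fibre of $S$ has a dense open subset all of whose lifts to characteristic $0$ are typical. The dimension of $S$ and the weight are arbitrary, isolated atypical points are included, and there is no condition on the ramification or the degree of the lifts. In level at least $3$ all these lifts are motivically generic. For instance, for all large $p$, every lift of a general quintic threefold over $\overline{\mathbb F}_p$ has the largest possible motivic Galois group. We also bound from below the dimension of the image of inertia at every lift. The proof combines $\delta$-flows, Deligne's canonical coordinates and the Ax--Schanuel theorem.

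\bigskip\noindent{\bf KEY WORDS:} algebraic cycle, canonical coordinates, $\delta$-flow, Hodge locus, motivic Galois group, ordinary crystal, unlikely intersection.

\bigskip\noindent{\bf MSC 2020:} 11G25, 11G35, 14C25, 14D07, 14F30, 14G20.

\section{Introduction}

\subsection{Motivation}

In a smooth projective family $X\to S$, the powers of certain fibres carry algebraic cycles that the general fibre lacks. Such fibres are called \emph{atypical} when a dimension count in the period domain does not account for them. The Zilber--Pink conjecture, as formulated by Baldi, Klingler and Ullmo (\cite{BKU}, Conj.~2.5), predicts that they are not Zariski dense in $S$. These authors treat the atypical subvarieties of positive period dimension (\cite{BKU}, Thm.~3.1). What remains are the isolated points. For Shimura varieties a proof of the full conjecture was recently announced \cite{OAI}. Beyond them, as far as we know, it is open even for quintic threefolds.

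Buium's $\delta$-geometry attacks such questions by finding arithmetic differential equations that special points satisfy. Buium and Vasiu show that several Zariski dense special loci of $\mathcal A_g$ lie in zero loci of $\delta$-modular forms (\cite{BV}, Thms.~9 and 10). They prove that their basic form $f^1$ defines a $\delta$-flow, i.e., a Frobenius lift, and deduce a non-density statement modulo $p$ for canonical lifts (\cite{BV}, Thms.~12 and 13 and the remark after the latter). They also ask for a theory that goes beyond $\mathcal A_g$.

Two things separate these results from the Zilber--Pink conjecture. They concern abelian varieties. And they see only points with coordinates in the Witt ring $W$ of $\overline{\mathbb F}_p$, whereas special points can be arbitrarily ramified at $p$. In this paper we remove both restrictions for the problem of non-density modulo $p$.

\subsection{Strategy}

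Let $n=\dim(S)$. On an ordinary residue disc the $p$-adic period map takes values in a graded unipotent group $\bN$ over $\Z_p$. Extra cycles force its value into a graded $\Q_p$-subgroup. We proceed in three steps.

\medskip\noindent{\bf 1.} Any $n$ independent characters of $\bN$ give multiplicative coordinates $q_1,\ldots,q_n$ on a general disc, and the Frobenius lift $q\mapsto q^p$ is a $\delta$-flow. An atypical point yields one more period that vanishes at a point whose coordinates are $p$-power roots of unity.

\smallskip\noindent{\bf 2.} This period satisfies a Frobenius recursion like that of a $p$-adic polylogarithm. Whatever the order of the roots of unity, the leading term of its value is the value, or a first derivative, of a function $g$ on a finite cover of the special fibre. Only finitely many functions $g$ occur.

\smallskip\noindent{\bf 3.} For large $p$, these functions and their derivatives are not identically zero. This follows from the complex Ax--Schanuel theorem by a transfer argument on jets.

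\subsection{Results}

First, we prove that the atypical points are not Zariski dense modulo $p$ (Theorem~\ref{T1}). Second, in level at least $3$ the same holds for all points at which the motivic Galois group of the adjoint motive drops (Theorem~\ref{T2}). Third, we prove a local statement, free of motives, on the size of inertia (Theorem~\ref{T3}). Hypersurfaces are treated in Corollary~\ref{C1}.

The closest earlier results are the following. The non-generic points over a fixed number field form a thin set (\cite{An2}, Sect.~5), and Hodge generic algebraic points are dense \cite{BBU}. Maulik and Poonen \cite{MP} prove that the locus where the Picard number jumps is $p$-adically nowhere dense. This gives small $p$-adic balls free of such points; in level at least $3$ we get whole residue discs, indexed by a Zariski open set. Urbanik \cite{U} studies positive-dimensional cycle loci in large characteristic. Arithmetic jet spaces are applied to the Zilber--Pink conjecture inside abelian varieties by Dogra and Pandit for curves \cite{DP}, and by Dogra and Saha for unramified points \cite{DS}.

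We borrow several ideas. Studying special points through their reductions and differentiating an obstruction modulo $p^2$ goes back to Raynaud \cite{R} and to Dwork and Ogus \cite{DO}, and its $\delta$-geometric form to Buium \cite{Bu}. The coordinates $q_i$ are Deligne's \cite{De2}. The recursion in Step 2 is modelled on Coleman's for polylogarithms \cite{Co}. Ax--Schanuel is used for $p$-adic period maps by Lawrence and Venkatesh \cite{LV}, and is carried to characteristic $p$ through jets in \cite{U}.

\subsection{Open problems}

We do not prove the Zilber--Pink conjecture in characteristic $0$. The following remain open.

\smallskip{\bf (a)} Control the atypical points in the residue discs that we exclude, and those with bad reduction.

\smallskip{\bf (b)} Replace motivated cycles by Hodge classes. What is missing is their compatibility with crystalline Frobenius.

\smallskip{\bf (c)} Treat small primes, non-ordinary primes and non-simple monodromy algebras.

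\subsection{Plan of the paper}

Section~\ref{S2} contains the definitions and statements, and Section~\ref{S3} the proofs. Section~\ref{S4} supplies the required Hodge theory and its transfer to characteristic $p$. It uses nothing from Section~\ref{S3} except the model fixed in Subsection~\ref{S31}.

\section{Main concepts and results}\label{S2}

\subsection{Typical points}\label{S21}

Let $E\subset\Qb\subset\C$ be a number field. Let $S$ be a smooth, geometrically connected, quasi-projective $E$-variety of dimension $n\geq1$, and let $f:X\to S$ be smooth and projective with geometrically connected fibres. Fix $w\geq 1$ and put $H:=R^wf_*\Q$.

Let $G$ be the identity component of the Zariski closure of the monodromy group of $H$; it is semisimple. Its Lie algebra $\g\subset\End(H)$ is a polarizable variation of Hodge structures of weight $0$. We write
$$\g_{s,\C}=\bigoplus_{i=-m}^m\g_s^i,\qquad \F^i:=\bigoplus_{j\geq i}\g^j_s,$$
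with $\g_s^m\neq0$, and call $m$ the \emph{level}. The grading is given by $\ad\mu_s$ for a unique $\mu_s\in\g_{s,\C}$. The derivative of the period map is a linear map $T_sS\to\g_{s,\C}/\F^0$. Throughout we assume:

\medskip{\bf (AX1)} The Lie algebra $\g_s$ is simple over $\Q$.

\smallskip{\bf (AX2)} The map $T_sS\to\g_{s,\C}/\F^0$ is injective for some $s$.

\medskip We use Andr\'e's semisimple Tannakian category of motives over $\Qb$ \cite{An2}. Its morphisms are the motivated cycles, which include all algebraic cycles. For $s\in S(\Qb)$ the Lie algebra $\g_s$ is the Betti realization of a submotive of $\End(H_s)$ (see Subsection~\ref{S31}). Let
$$\h_s\subset\operatorname{Der}(\g_s)=\g_s$$
be the Lie algebra of the motivic Galois group of this submotive. It is again a submotive. As motivated cycles are Hodge classes, $\mu_s\in\h_{s,\C}$.

\begin{df}
A point $s\in S(\Qb)$ is \emph{generic} if $\h_s=\g_s$. It is \emph{typical} if the map
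\begin{equation}\label{E1}
T_sS\to\g_{s,\C}/(\F^0+\h_{s,\C})
\end{equation}
is surjective, and \emph{atypical} otherwise.
\end{df}

The target of (\ref{E1}) is the normal space to the subdomain of the period domain defined by $\h_s$. So $s$ is typical when the period map is transverse to that subdomain. If a special subvariety defined by motivated cycles has more than the expected dimension, then all its algebraic points are atypical. In particular $s$ is atypical when the subdomain has codimension greater than $n$.

\subsection{Reductions}

Fix a model of $f$ that is smooth and projective over a smooth $\cO_E[1/N]$-scheme $\cS$ with geometrically connected fibres. For a prime $p$ put $k:=\overline{\mathbb F}_p$, $W:=W(k)$ and $K:=W[1/p]$, and let $\sigma$ be the Frobenius automorphism of $W$.

A \emph{place} over $p\nmid N$ is an embedding $v:\Qb\to\Kb$. It defines a $k$-variety $\cS_v$. A point $s\in S(\Qb)$ is a \emph{lift} of $x_0\in\cS_v(k)$ if $v(s)$ extends to a point of $\cS(\cO_{\Kb})$ that reduces to $x_0$.

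\subsection{Main results}

\begin{thm}\label{T1}
There exist an integer $N_1$ and a number field $E_1$ with the following property. Let $v$ be a place over a prime $p\nmid N_1$. Assume that one of the following two conditions holds:

\smallskip{\bf (i)} the prime $p$ splits completely in $E_1$;

\smallskip{\bf (ii)} the $w$-th crystalline cohomology of some fibre over $\cS_v(k)$ is ordinary.

\smallskip\noindent Then there exists a dense open subset $\cU\subset\cS_v$ such that every lift of every point of $\cU(k)$ is typical.
\end{thm}

\begin{rem}
Equivalently, the reductions of the $v$-integral atypical points are not Zariski dense in $\cS_v$. If $S$ is a curve, these points lie in finitely many residue discs.
\end{rem}

\begin{thm}\label{T2}
Assume $m\geq3$, and let $v$ and $\cU$ be as in Theorem~\ref{T1}. Then every lift of every point of $\cU(k)$ is generic.
\end{thm}

\begin{rem}
Genericity is not inherited from the special fibre: the powers of a variety over a finite field carry the cycles built from Frobenius. Theorem~\ref{T2} says that no deformation to characteristic $0$ retains enough cycles to cut down $\g$. It applies to every family of threefolds with $h^{3,0}\neq0$ that satisfies (AX2) and has Zariski dense monodromy in the symplectic group. The level is essential: for elliptic curves every residue disc contains CM points.
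\end{rem}

\begin{thm}\label{T3}
Let $v$ be as in Theorem~\ref{T1}. One can choose $\cU$ so that the following also holds. For every finite extension $L/K$ and every $x\in\cS(\cO_L)$ reducing into $\cU$, the Zariski closure of the image of $\Gal(\Kb/L)$ in $\mathrm{GL}(H^w_{\text{\'et}}(X_{x,\Kb},\Q_p))$ has dimension at least
$$1+\dim(\g_\C/\F^0)-n.$$
\end{thm}

\begin{rem}
For $\mathcal A_g$ the bound is $1$, and it is attained by canonical lifts.
\end{rem}

\begin{cor}\label{C1}
Let $r\geq2$ and $d\geq5$. For each place $v$ over a sufficiently large prime there is a dense open set of smooth hypersurfaces of degree $d$ in $\mathbb P^{r+1}_k$ with the following properties. Let $Y$ be a hypersurface over $\Qb$ whose reduction at $v$ lies in this set.

\smallskip{\bf (a)} If $r\geq3$ and $(r,d)\neq(4,5)$, then the motivic Galois group of $H^r_{\mathrm{prim}}(Y)$ contains the symplectic group ($r$ odd) or the special orthogonal group ($r$ even) of the intersection form.

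\smallskip{\bf (b)} If $r=2$, then the Picard number of $Y$ is at most $1+\big(\binom{d+3}3-16\big)/\binom{d-1}3$. For $d\geq18$ it is therefore at most $2$.
\end{cor}

\section{Proofs of the main results}\label{S3}

Subsections~\ref{S31} to \ref{S33} describe the crystal attached to $\g$. Subsections~\ref{S34} and \ref{S35} construct the set $\cU$. Subsection~\ref{S36} contains the key local statement, from which the theorems are deduced in Subsection~\ref{S37}.

\subsection{The adjoint crystal}\label{S31}

We may enlarge $E$ and $N$, and replace $S$ by a geometrically connected affine scheme $S'$ \'etale over it. Indeed, take for $\cU$ the image of the set found for $S'$, and use that the rings $\cO_L$ are strictly henselian. So we assume that the Zariski closure of the monodromy group is connected and that (AX2) holds at every point. We also assume that $\cS$ is affine, has \'etale coordinates $t_1,\ldots,t_n$, and has a section $s_0$ over $\Lambda:=\cO_E[1/N]$.

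As $G$ is reductive, it is the pointwise stabilizer of $\mathbb T^G$ for some finite sum $\mathbb T$ of tensor spaces on $H$ and its dual. Up to Tate twists, $\mathbb T$ is a sum of K\"unneth summands of the cohomology of fibre powers of $X\to S$. By Deligne's global invariant cycle theorem (\cite{De1}, Thm.~4.1.1), $\mathbb T^G$ is the image of the cohomology of smooth projective compactifications of these fibre powers. Hence $\mathbb T^G_s$ is a submotive, and so is its annihilator $\g_s$. The same description gives the de Rham realization $M\subset\End(\mathcal H^w_{\mathrm{dR}})$ of $\g$ over $E$. It is a bundle of Lie algebras with a connection $\nabla$ and a filtration $\F^\bullet$.

Shrinking $S$ and enlarging $N$ further, we arrange the following.

\smallskip{\bf (1)} The relative Hodge and de Rham cohomology sheaves are locally free, the Hodge spectral sequence degenerates, and $M$ extends to a filtered direct summand of $\End(\mathcal H^w_{\mathrm{dR}})$ over $\cS$.

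\smallskip{\bf (2)} The Killing form of $M$ is perfect, so all derivations are inner. The identity components of the fibres of $\Aut(M)$ form an open and closed subgroup scheme $\Aut^0(M)$. The filtration of $M_{s_0}$ is split by a Lie algebra grading over $\Lambda$.

\smallskip{\bf (3)} The compactifications above have smooth projective models over $\Lambda$.

\smallskip{\bf (4)} Every prime $p\nmid N$ is unramified in $E$ and exceeds $w+1$, $4m+2$ and the constant $C$ of Proposition~\ref{P5}.

\medskip Fix a place $v$ over $p\nmid N$. Let $R$ be the $p$-adic completion of the coordinate ring of an affine open subscheme of $\cS_W$, and $\phi$ a Frobenius lift on $R$. Crystalline Frobenius gives a $\phi$-semilinear horizontal map $\Phi_\phi$ on $\End(\mathcal H^w_{\mathrm{dR}})\otimes R[1/p]$ that preserves the bracket. It preserves $M\otimes R[1/p]$, and
\begin{equation}\label{E2}
\textstyle\sum_ip^{-i}\Phi_\phi(\F^iM)\ \text{ generates }\ M\otimes R\ \text{ over }R.
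\end{equation}
To see this, note that both assertions can be checked at the $\phi$-equivariant $W$-points, as there is one in each residue disc. At such a point the first holds by (3), because restriction maps commute with Frobenius. The second holds for $\mathcal H^w_{\mathrm{dR}}$ by Mazur's theorem \cite{Ma}. It then holds for $\End(\mathcal H^w_{\mathrm{dR}})$, and for its Frobenius-stable filtered direct summand $M$.

\subsection{Generic ordinarity}\label{S32}

Let $V_i\subset M/pM$ be the subbundle generated by the image of $\sum_{j\leq i}p^{-j}\Phi_\phi(\F^jM)$. This is the conjugate filtration. It is horizontal, by Griffiths transversality and because $p$ divides $d\phi$. A point of $\cS_v$ is \emph{ordinary for $M$} if there $V_i\oplus\F^{i+1}=M/pM$ for all $i$. Equivalently, the Newton and Hodge polygons of $M$ agree at that point (\cite{De2}, Prop.~1.3.2).

\begin{prop}\label{P1}
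There is a number field $E_1$ such that, under either condition of Theorem~\ref{T1}, the open set of points of $\cS_v$ that are ordinary for $M$ is non-empty.
\end{prop}

\noindent{\it Proof.} Under (ii), the conjugate and Hodge filtrations are generically opposite on $\mathcal H^w_{\mathrm{dR}}$. So they are opposite on its endomorphisms, and hence on $M$.

We turn to (i). For $p\nmid N$ the group $\Gal(\Qb/E)$ acts on $\g_{s_0}\otimes\Q_p$ by Lie algebra automorphisms. Consider the induced homomorphism to the finite group $\Aut/\Aut^0$, whose order does not depend on $p$. It is unramified outside $Np$. It is also unramified above $p$, because the regular representation of $\Aut/\Aut^0$ yields a crystalline representation with finite image. By Hermite's theorem, only finitely many fields are cut out as $p$ varies. Let $E_1$ contain all of them.

Assume that $p$ splits completely in $E_1$. Then $s_0$ is a $\Z_p$-point, and crystalline Frobenius is a linear automorphism $\Phi$ of $M_{s_0}\otimes\Q_p$. It acts trivially on the crystalline realization of every representation of $\Aut/\Aut^0$, so it lies in $\Aut^0$. Let $\nu$ be the cocharacter of the grading $M_{s_0}=\bigoplus M^i_{s_0}$ given by (2). By (\ref{E2}), $\alpha:=\Phi\,\nu(p)^{-1}$ preserves the lattice, so $\alpha\in\Aut^0(M_{s_0})(\Z_p)$. At the reduction of $s_0$ we have $V_i=\alpha(\bigoplus_{j\leq i}M_{s_0}^j)$. Thus $\alpha^{-1}V_\bullet$ is opposite to $\F^\bullet$. As $V_\bullet$ is horizontal, Proposition~\ref{P5}~(b) shows that each map $V_i\to(M/pM)/\F^{i+1}$ has non-zero determinant. \hfill$\square$

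\subsection{Periods on ordinary residue discs}\label{S33}

From now on we choose $R$ so that $\operatorname{Spec}(R/pR)$ is non-empty and ordinary for $M$. We fix a Frobenius lift $\phi_0$ on $R$.

By \cite{Ka}, Thm.~2.4.2 and \cite{De2}, Props.~1.3.2 and 1.3.6, $M\otimes R$ has a slope filtration $U_\bullet$. It is stable under $\nabla$ and $\Phi$, it is opposite to $\F^\bullet$, and $(U_i/U_{i-1},p^{-i}\Phi)$ is a unit-root crystal. The $\Z_p$-local systems attached to these unit-root crystals form a local system $\mathcal T$ of graded Lie algebras. Let $I$ be a connected finite \'etale cover of $\operatorname{Spec}(R/pR)$ over which $\mathcal T/p\mathcal T$ becomes a constant graded $\Fp$-Lie algebra $\bar\ft$.

Fix $x_0\in I(k)$. Let $A$ be the completed local ring of $R$ at its image; it is a power series ring over $W$ in $n$ variables. Let $\ft=\bigoplus\ft^i$ be the fibre of $\mathcal T$ at $x_0$, so $\ft/p\ft=\bar\ft$. The splitting by the submodules $U_i\cap\F^i$ identifies $M\otimes A$ with $\ft\otimes A$ as Lie algebras, with $\F^i=\ft^{\geq i}\otimes A$ and $U_i=\ft^{\leq i}\otimes A$. Put
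$$\fn:=\ft^{<0},\qquad\bN:=\exp(\ad\fn).$$
By (4), $\bN$ is a unipotent group scheme over $\Z_p$ and $\log:\bN\to\fn$ is an isomorphism of schemes. Let $p^{\deg}$ act on $\ft^i[1/p]$ by $p^i$, and let $\varrho$ be conjugation by $p^{\deg}$ on $\bN_{\Q_p}$. Thus $\varrho$ multiplies $\ft^{-i}$ by $p^{-i}$.

The connection is trivial on each $U_i/U_{i-1}$ and lowers $\F^\bullet$ by at most one step. Hence
$$\nabla=d+\ad\eta,\qquad\eta=\sum_l\eta_l\,dt_l,\qquad\eta_l\in\ft^{-1}\otimes A.$$
For each Frobenius lift $\phi$ of $A$ we can write $\Phi_\phi=\gamma_\phi\circ p^{\deg}\circ(1\otimes\phi)$ with $\gamma_\phi\in\bN(A[1/p])$. By (\ref{E2}), $\gamma_0:=\gamma_{\phi_0}$ lies in $\bN(A)$.

A bar denotes reduction modulo $p$. As $M\otimes\cO_I=\bar\ft\otimes\cO_I$, the elements $\bar\eta_l$ and $\bar\gamma_0$ are defined on the whole of $I$. We write $\bar\eta_l^{(p)}$ for $(1\otimes\phi_0)(\bar\eta_l)$, which is obtained by raising coordinates to the $p$-th power.

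\begin{lemma}\label{L1}
Let $\phi$ be a Frobenius lift of $A$ and put $z_l:=(\phi(t_l)-\phi_0(t_l))/p$. Then $\gamma_\phi\in\bN(A)$ and
$$\bar\gamma_\phi=\bar\gamma_0\cdot\exp\Big(\sum_l\bar z_l\,\bar\eta_l^{(p)}\Big).$$
\end{lemma}

\noindent{\it Proof.} For $u\in\ft^i$, Taylor's formula reads
$$\Phi_\phi(u)=\sum_\alpha\frac{(pz)^\alpha}{\alpha!}\,\Phi_{\phi_0}(\nabla^\alpha u).$$
The components of $\nabla^\alpha u$ have degrees $i-e$ with $0\leq e\leq\min(|\alpha|,2m)$. After division by $p^i$, such a component contributes with the factor $p^{|\alpha|-e}/\alpha!$. As $p\geq2m+3$, this factor is divisible by $p$ unless $e=|\alpha|$. The component with $e=|\alpha|$ is $\prod_l(\ad\eta_l)^{\alpha_l}u$, and the $\eta_l$ commute because $\nabla$ is integrable. Summing these terms gives the formula. \hfill$\square$

\medskip Let $\cO$ be the ring of analytic functions on the residue disc of $x_0$, an open unit polydisc over $K$.

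\begin{lemma}\label{L2}
The following two properties hold:

\smallskip{\bf (a)} There is $b\in\bN(\cO)$ that identifies $(\ft\otimes K,\,p^{\deg}\otimes\sigma)$ with the isocrystal of horizontal sections of $M\otimes\cO$. For every Frobenius lift $\phi$ of $A$ we have
\begin{equation}\label{E3}
db\cdot b^{-1}=-\eta,\qquad b=\gamma_\phi\cdot\varrho(\phi(b)).
\end{equation}

{\bf (b)} Let $o$ be a $W$-point of the disc that is equivariant for some $\phi$, and let $\mathfrak j\subset A$ be its ideal. Then the component of degree $-i$ of $\log b(o)$ lies in $p^i\ft^{-i}\otimes W$. Moreover, $b$ is integral modulo $\mathfrak j^p$, and its reduction modulo $(p,\mathfrak j^{C+1})$ satisfies the hypothesis on $b$ in Proposition~\ref{P5}~(a).
\end{lemma}

\noindent{\it Proof.} By Dwork's argument the horizontal sections converge on the disc. They form an isocrystal over $k$ that does not depend on $\phi$, and its slope decomposition splits $U_\bullet$. Let $b$ send $u\in\ft^i$ to the horizontal section of slope $i$ that lifts it. Then $b$ is a Lie algebra automorphism inducing the identity on the $U_i/U_{i-1}$, so $b\in\bN(\cO)$. The identities $\nabla(bu)=0$ and $\Phi_\phi(bu)=p^ibu$ give (\ref{E3}).

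For (b), evaluating (\ref{E3}) at $o$ gives $\sigma(b(o))=\varrho^{-1}(\gamma_\phi(o)^{-1}b(o))$. By induction on $i$, the component $c$ of degree $-i$ of $\log b(o)$ satisfies $\sigma(c)=p^i(c+c')$ with $c'$ integral. This forces $c$ to be integral, and then divisible by $p^i$. The differential equation shows that the Taylor coefficients of $b$ of order less than $p$ are integral. So $\bar b$ is the horizontal frame that is the identity at $x_0$, and in this frame the Hodge filtration is $\bar b^{-1}(\bar\ft^{\geq i})$. \hfill$\square$

\subsection{Flows and canonical coordinates}\label{S34}

We extend a linear form $\chi$ on $\ft^{-1}$ by zero to $\fn$. Composed with $\log$ it gives a character $\bN\to\mathbb G_a$, which we also denote by $\chi$. The same convention applies modulo $p$.

Let $\chi=(\chi_1,\ldots,\chi_n)$ be independent linear forms on $\bar\ft^{-1}$. Put
$$J_\chi:=\det(\chi_i(\bar\eta_l))\in\cO(I),$$
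and let $I_\chi\subset I$ be the locus where $J_\chi\neq0$. We have
$$\chi_i\Big(\bar\gamma_0\exp\Big(\sum_lz_l\bar\eta_l^{(p)}\Big)\Big)=\chi_i(\bar\gamma_0)+\sum_lz_l\,\chi_i(\bar\eta_l)^p.$$
So there is a unique $z\in\cO(I_\chi)^n$ for which these $n$ expressions vanish. For this $z$ put
$$\bar\gamma_\chi:=\bar\gamma_0\exp\Big(\sum_lz_l\bar\eta_l^{(p)}\Big)\in\bN(\cO(I_\chi)).$$
Let $\partial_1,\ldots,\partial_n$ be the vector fields on $I_\chi$ dual to the forms $-\chi_i(\bar\eta)$. For $a\in\Fp^n$ put $\partial_a:=\sum a_i\partial_i$.

\begin{rem}
The $z_l$ are fibre coordinates on the first $p$-jet space, and Lemma~\ref{L1} exhibits $\bar\gamma_\phi$ as a $\delta$-function of order $1$. Its part of degree $-1$ plays the role of the form $f^1$ of \cite{BV}. Setting $n$ of its components equal to zero defines a $\delta$-flow, as in \cite{BV}, Thm.~12. The other components, restricted to this flow, are the obstructions that we use.
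\end{rem}

\begin{lemma}\label{L3}
Let $x_0\in I_\chi(k)$, and lift the $\chi_i$ to linear forms on $\ft^{-1}$. Put $y_i:=\chi_i(b)$. Then there are $q_i\in A$ with $\log q_i=y_i$ and $A=W[[q_1-1,\ldots,q_n-1]]$. Modulo $p$ we have $\partial_i=q_i\,\partial/\partial q_i$. For the Frobenius lift $\phi$ with $\phi(q_i)=q_i^p$ we have $\chi_i(\gamma_\phi)=0$ for all $i$, and $\bar\gamma_\phi=\bar\gamma_\chi$.
\end{lemma}

\noindent{\it Proof.} Write $A=W[[u_1,\ldots,u_n]]$ and let $\phi'(u_l)=u_l^p$. By (\ref{E3}) we have $\phi'(y_i)-py_i=-p\chi_i(\gamma_{\phi'})\in pA$. By Lemma~\ref{L2}~(b) we have $y_i(0)\in pW$. The Dieudonn\'e--Dwork lemma now gives $q_i:=\exp(y_i)\in1+(p,u)A$. As $d\log q_i=-\chi_i(\eta)$ and $J_\chi(x_0)\neq0$, the $q_i-1$ are coordinates and $\partial_i$ is as stated.

Since $\phi(y_i)=py_i$, Equation (\ref{E3}) gives $\chi_i(\gamma_\phi)=y_i-p^{-1}\phi(y_i)=0$. The last assertion follows from Lemma~\ref{L1} and the uniqueness of $z$. \hfill$\square$

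\begin{df}
A \emph{test datum} for $\ft$ is a quadruple $\tau=(\chi,c,j,\ell)$ subject to the following three conditions:

\smallskip{\bf (TAX1)} $\chi=(\chi_1,\ldots,\chi_n)$ is an $n$-tuple of linear forms on $\ft^{-1}$ that are independent modulo $p$.

\smallskip{\bf (TAX2)} $0\leq c\leq n$ and $1\leq j\leq m$ are integers, and $c=n$ if $j=1$.

\smallskip{\bf (TAX3)} Let $\fa\subset\fn$ be the common kernel of $\chi_1,\ldots,\chi_c$. Then $\ell:\fa\to\Z_p$ is a surjective linear form that vanishes on $[\fa,\fa]$ and in all degrees other than $-j$.

\smallskip\noindent Test data for $\bar\ft$ are defined in the same way over $\Fp$.
\end{df}

The map $\lambda:=\ell\circ\log$ is a character of the group $\bN_\fa:=\exp(\ad\fa)$, and $\lambda\circ\varrho=p^{-j}\lambda$. A test datum for $\ft$ reduces to one for $\bar\ft$, and there are only finitely many of the latter. To each of them we attach the function
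$$g_\tau:=\lambda(\bar\gamma_\chi)\in\cO(I_\chi).$$

\subsection{Non-vanishing}\label{S35}

\begin{prop}\label{P2}
The following two properties hold:

\smallskip{\bf (a)} For every $n$-tuple $\chi$ of independent linear forms on $\bar\ft^{-1}$ we have $J_\chi\neq0$.

\smallskip{\bf (b)} For every test datum $\tau$ for $\bar\ft$ and every non-zero $a\in\Fp^n$ we have $\partial_ag_\tau\neq0$. In particular $g_\tau\neq0$.
\end{prop}

\noindent{\it Proof.} Up to sign, $J_\chi$ is the Jacobian determinant of $\chi(\bar b)$ at any point of $I$. So (a) follows from Lemma~\ref{L2}~(b) and Proposition~\ref{P5}~(a).

For (b), take $x_0\in I_\chi(k)$ and use the notation of Lemma~\ref{L3}. We work in
$$B:=A/(q_1-1,\ldots,q_n-1)^p=W[y_1,\ldots,y_n]/(y_1,\ldots,y_n)^p.$$
By Lemma~\ref{L2}~(b) we can write $\log b=\sum c_{i,\alpha}y^\alpha$ with $c_{i,\alpha}\in\ft^{-i}\otimes W$. Put $\beta:=\gamma_\phi^{-1}b\in\bN(B)$. By (\ref{E3}) we have $\beta=\varrho(\phi(b))$. As $\phi(y_i)=py_i$, this gives
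$$\log\beta=\sum_{i,\alpha}p^{|\alpha|-i}\sigma(c_{i,\alpha})\,y^\alpha.$$
All coefficients on the right are integral, and those with $|\alpha|>i$ vanish modulo $p$. So $\bar\beta=P(y)$ for a polynomial map $P:\mathbb A^n_k\to\bN_k$ such that the component of degree $-i$ of $\log P$ is a polynomial of degree at most $i$. As $\chi_i(\gamma_\phi)=0$, we have $\chi_i(P(y))=y_i$.

We can therefore define a polynomial function on $\fn\otimes k$ by
$$\Psi(\xi):=\lambda\big(\exp(\xi)\cdot P(\chi(\xi))^{-1}\big).$$
By the Baker--Campbell--Hausdorff formula it has degree at most $j\leq m$. In $B/pB$ we have
$$\Psi(\log\bar b)=\lambda(\bar b\,\bar\beta^{-1})=\lambda(\bar\gamma_\phi)=g_\tau.$$

Choose $\xi_0\in\fa$ of degree $-j$ with $\ell(\xi_0)=1$. By (TAX2), all of $\chi_1,\ldots,\chi_n$ vanish on $\xi_0$. Hence $\Psi(u\xi_0)=u+\Psi(0)$, and $d\Psi,d\chi_1,\ldots,d\chi_n$ are independent at $0$.

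Let $h:\fn\otimes k\to\mathbb A^n_k$ have as components $\Psi$ and $n-1$ independent combinations $\sum_ie_i\chi_i$ with $\sum_ie_ia_i=0$. The Jacobian determinant of $h(\log\bar b)$ with respect to the $y_i$ is a non-zero constant times $\partial_ag_\tau$. It is non-zero by Proposition~\ref{P5}~(a). \hfill$\square$

\medskip Let $I^\circ\subset I$ be the locus where none of the finitely many functions $J_\chi$, $g_\tau$ and $\partial_ag_\tau$ (with $a\neq0$) vanishes. As $I$ is irreducible, $I^\circ$ is open and dense. {\it We define $\cU$ to be the image of $I^\circ$ in $\cS_v$.}

\subsection{Points of arbitrary ramification}\label{S36}

In this subsection $x_0\in I^\circ(k)$.

\begin{lemma}\label{L4}
Let $\tau$ be a test datum for $\ft$, and let $q_1,\ldots,q_n$ be the coordinates of Lemma~\ref{L3}. Let $\zeta$ be a point of the residue disc whose coordinates $q_i(\zeta)$ are $p$-power roots of unity. Then $b(\zeta)\in\bN_\fa(\Kb)$ and $\lambda(b(\zeta))\neq0$.
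\end{lemma}

\noindent{\it Proof.} We view $b$ and $\gamma:=\gamma_\phi$ as power series in $q-1$, and we let an exponent $\sigma^i$ denote the action on coefficients. Put $g:=\lambda(\gamma)\in W[[q-1]]$; it reduces to $g_\tau$.

We have $\chi_l(b^{\sigma^i})=\log q_l$. So every $b^{\sigma^i}$ takes values in $\bN_\fa$ at torsion points, and we can put $f_i:=\lambda(b^{\sigma^i}(\zeta^{p^i}))$. Equation (\ref{E3}) reads $b(q)=\gamma(q)\,\varrho(b^\sigma(q^p))$. Twisting it by $\sigma^i$ and applying $\lambda$ gives
\begin{equation}\label{E4}
f_i=g^{\sigma^i}(\zeta^{p^i})+p^{-j}f_{i+1}.
\end{equation}

In the same way, $\theta:=\lambda(b(1))$ satisfies $\theta=g(1)+p^{-j}\sigma(\theta)$. By Lemma~\ref{L2}~(b) we have $\theta\in p^jW$. Hence
\begin{equation}\label{E5}
p^{-j}\sigma(\theta)\equiv-g(1)\pmod p.
\end{equation}
As $g_\tau(x_0)\neq0$, we get $\theta\neq0$. This settles the case $\zeta=1$.

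Let now $\zeta$ have exact order $p^e$ with $e\geq1$. Then $f_e=\sigma^e(\theta)$. Iterating (\ref{E4}) and using (\ref{E5}), we get in $\cO_{\Kb}$ the congruence
$$p^{(e-1)j}f_0\equiv g^{\sigma^{e-1}}(\zeta^{p^{e-1}})-g^{\sigma^{e-1}}(1)\pmod p.$$
Write $\zeta^{p^{e-1}}=(\omega^{a_1},\ldots,\omega^{a_n})$, with $\omega$ a primitive $p$-th root of unity and $0\neq a\in\Fp^n$. The right-hand side lies in $W[\omega]$. Modulo $(\omega-1)^2$, which divides $p$, it equals
$$(\partial_ag_\tau)(x_0)^{p^{e-1}}\cdot(\omega-1).$$
This is non-zero because $x_0\in I^\circ$. So $f_0\neq0$. \hfill$\square$

\begin{prop}\label{P3}
Let $x$ be any $\Kb$-point of the residue disc of $x_0$. Let $\fm\subset\fn\otimes\Q_p$ be a graded $\Q_p$-subalgebra such that $\log b(x)\in\fm\otimes\Kb$. Then the map
$$\eta(x):T_xS\to(\fn\otimes\Kb)/(\fm\otimes\Kb)$$
is surjective. In particular, $\fm$ has codimension at most $n$.
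\end{prop}

\noindent{\it Proof.} Note that $\ft^{-1}$ has rank at least $n$, by (AX2). Let $c'$ be the codimension of $\fm^{-1}$ in $\ft^{-1}\otimes\Q_p$. Choose a $\Z_p$-basis $\chi_1,\chi_2,\ldots$ of the dual of $\ft^{-1}$ whose first $c'$ members span the annihilator of $\fm^{-1}$. Put $\chi:=(\chi_1,\ldots,\chi_n)$. We first exclude two cases.

\smallskip{\it Case 1}: $c'>n$. Put $c:=n$ and $j:=1$, and let $\ell$ be the restriction of $\chi_{n+1}$ to $\fa$.

\smallskip{\it Case 2}: $c'\leq n$, and $\fm^{-j}\neq\ft^{-j}\otimes\Q_p$ for some $j\geq2$. Take the least such $j$ and put $c:=c'$. Let $\ell:\ft^{-j}\to\Z_p$ be a surjective form that vanishes on $\fm^{-j}$, extended by zero to $\fa$. In degrees greater than $-j$ the algebras $\fa\otimes\Q_p$ and $\fm$ coincide. So $\ell$ vanishes on $[\fa,\fa]$.

\smallskip In both cases $(\chi,c,j,\ell)$ is a test datum, $b(x)\in\bN_\fa(\Kb)$, and $\lambda(b(x))=0$. For $i\leq c$ we have $\log q_i(x)=\chi_i(b(x))=0$, so $q_i(x)$ is a $p$-power root of unity.

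Let $Z$ be the open polydisc defined by the equations $q_i=q_i(x)$ for $i\leq c$. On $Z$ the map $b$ takes values in $\bN_\fa$. We claim that $\lambda(b)$ is constant on $Z$. If $j=1$, then $Z$ is a point. If $j\geq2$, then $d\lambda(b)=-\ell(\eta|_Z)=0$, because $\eta$ has degree $-1$. The claim follows.

Hence $\lambda(b)$ vanishes at the point $(q_1(x),\ldots,q_c(x),1,\ldots,1)$ of $Z$. This contradicts Lemma~\ref{L4}.

Therefore $c'\leq n$, and $\fm$ contains $\ft^{-j}$ for all $j\geq2$. The target of $\eta(x)$ then has coordinates $\chi_1,\ldots,\chi_{c'}$. As $J_\chi(x_0)\neq0$, the forms $\chi_i(\eta)$ with $i\leq c'$ are independent at $x$. \hfill$\square$

\subsection{End of the proofs}\label{S37}

We use the following standard facts for $x\in\cS(\cO_L)$, with $L/K$ finite. The $p$-adic \'etale cohomology of $X_x$ is crystalline, and $D_{\mathrm{cris}}$ of it is the crystalline cohomology of the special fibre \cite{Fa,Ts}. The latter is the isocrystal of horizontal sections on the residue disc, and its identification with de Rham cohomology over $L$ is evaluation at $x$ (\cite{BO}, Sect.~2). For all smooth projective varieties, the de Rham comparison isomorphism respects products, Poincar\'e duality and cycle classes \cite{Fa}. It therefore respects the Lefschetz involution, and so it matches the \'etale and de Rham realizations of every motivated cycle.

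\medskip\noindent{\it Proof of Theorem~\ref{T1}.} By Proposition~\ref{P1} the constructions above apply. Let $s\in S(\Qb)$ lift a point of $\cU(k)$. Choose $x_0\in I^\circ(k)$ above that point, and let $x:=v(s)$.

By semisimplicity there is a motivated projector $\epsilon$ of $\g_s$ onto $\h_s$. Its \'etale realization commutes with $\Gal(\Kb/L)$ for some finite $L/K$. So its de Rham realization is the value at $x$ of an endomorphism of the isocrystal of horizontal sections. By Lemma~\ref{L2}~(a) it has the form
$$\epsilon_{\mathrm{dR}}=b(x)\,\epsilon_0\,b(x)^{-1},$$
with $\epsilon_0$ a $\Q_p$-linear endomorphism of $\ft\otimes\Q_p$ that preserves the grading.

Thus $\epsilon_{\mathrm{dR}}$ preserves $U_\bullet$ and induces $\epsilon_0$ on the associated graded space. It also preserves $\F^\bullet$, so it preserves the grading. Hence $\epsilon_{\mathrm{dR}}=\epsilon_0$, and $b(x)$ commutes with $\epsilon_0$.

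Let $\h\subset\ft\otimes\Q_p$ be the image of $\epsilon_0$. It is a graded subalgebra, and $\h\otimes\Kb$ is the de Rham realization of $\h_s$. We have shown that $\log b(x)$ normalizes $\h\otimes\Kb$.

Since $\mu_s\in\h_{s,\C}$, the quotient by $\h_s$ of the normalizer of $\h_s$ is of type $(0,0)$. This is a statement about the Hodge filtration over $\Qb$, so it also holds over $\Kb$. Thus $\h$ and its normalizer agree in all non-zero degrees. Consequently $\log b(x)\in\fm\otimes\Kb$, where $\fm:=\h\cap(\fn\otimes\Q_p)$.

The map (\ref{E1}) is defined over $\Qb$, and its extension to $\Kb$ is the map of Proposition~\ref{P3}. So it is surjective. \hfill$\square$

\medskip\noindent{\it Proof of Theorem~\ref{T2}.} By Griffiths transversality the image of $T_sS$ lies in degree $-1$. So at a typical point $\h_{s,\C}$ contains $\g_s^{-i}$ for all $i\geq2$. Now apply Lemma~\ref{L5}. \hfill$\square$

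\medskip\noindent{\it Proof of Theorem~\ref{T3}.} Let $D$ be the isocrystal $\ft\otimes K$ of Lemma~\ref{L2}~(a), with the filtration $b(x)^{-1}(\ft^{\geq i}\otimes L)$. Its slopes equal its Hodge numbers. So it is a weakly admissible subobject of $D_{\mathrm{cris}}(\End H^w_{\text{\'et}})$, and it corresponds to a subrepresentation $V$. It suffices to bound the dimension of the Zariski closure of the Galois image on $V$.

The Tannakian categories generated by $V$ and by $D$ are equivalent. The second has the fibre functor $D'\mapsto\bigoplus_i(D')^{\Phi=p^i}$ over $\Q_p$. Let $\mathbf P\subset\mathrm{GL}(\ft\otimes\Q_p)$ be its group. Then $\dim\mathbf P$ is the dimension that we seek, and $\mathbf P$ contains the grading cocharacter.

By Chevalley's theorem, $\mathbf P$ is the stabilizer of a line $\Q_pu$ in a tensor construction. This line defines an admissible subobject of rank one. So $u$ is homogeneous of some degree $i$, and $b(x)u\in\F^i$. As $b(x)u-u$ has only components of degree less than $i$, we get $b(x)u=u$. Thus $b(x)\in\mathbf P(\Kb)$.

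Hence $\fm:=\operatorname{Lie}(\mathbf P)\cap\ad(\fn\otimes\Q_p)$ satisfies the hypothesis of Proposition~\ref{P3}. We get $\dim\mathbf P\geq1+\dim\fm\geq1+\dim\fn-n$. \hfill$\square$

\medskip\noindent{\it Proof of Corollary~\ref{C1}.} In the space of smooth equations of degree $d$, choose a slice $S$ such that the action map from $\mathrm{GL}_{r+2}\times S$ is \'etale. Then $n=\binom{d+r+1}d-(r+2)^2$. The group $G$ is the full symplectic or special orthogonal group \cite{Be}, so (AX1) holds. Griffiths' infinitesimal Torelli theorem gives (AX2). Condition (ii) holds for all large $p$ by \cite{Il}. We take the image of $\mathrm{GL}_{r+2}\times\cU$ as our open set.

In case (a) the level is at least $3$ (\cite{BKU}, Cor.~1.6), and Theorem~\ref{T2} applies.

In case (b), let $\rho$ be the Picard number. The algebra $\h_s$ kills the space $\mathrm{NS}_0$ of primitive divisor classes, which has dimension $\rho-1$. So the target of (\ref{E1}) surjects onto $\operatorname{Hom}(\mathrm{NS}_0,H^{0,2})$. Theorem~\ref{T1} gives $(\rho-1)\binom{d-1}3\leq n$. Finally, $n<2\binom{d-1}3$ for $d\geq18$. \hfill$\square$

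\section{Background and required results in Hodge theory}\label{S4}

We keep the assumptions and the model of Subsection~\ref{S31}, except for condition (4). We consider the variation $\g$, whose algebraic monodromy group is $G^{\mathrm{ad}}$. Let $\check D$ be the $G^{\mathrm{ad}}(\C)$-orbit of the Hodge filtration, and let $\pi$ be the germ at a point $s\in S(\C)$ of the period map to $\check D$.

\subsection{A consequence of the Ax--Schanuel theorem}

We use the theorem of Bakker and Tsimerman (\cite{BT}, Thm.~1.1), which reads as follows. Let $\mathcal W\subset S\times\check D$ be the graph of the multivalued period map. Let $\mathcal V\subset S\times\check D$ be an algebraic subvariety, and let $\mathcal Y$ be an analytic component of $\mathcal V\cap\mathcal W$ with
$$\operatorname{codim}\mathcal Y<\operatorname{codim}\mathcal V+\operatorname{codim}\mathcal W.$$
Then the projection of $\mathcal Y$ to $S$ lies in a proper weak Mumford--Tate subvariety. Along such a subvariety the local period maps take values in proper algebraic subvarieties of $\check D$.

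\begin{prop}\label{P4}
The following two properties hold:

\smallskip{\bf (a)} The image of $\pi$ is Zariski dense in $\check D$.

\smallskip{\bf (b)} Let $h$ be a dominant rational map from $\check D$ to $\mathbb A^n$ that is regular at $\pi(s)$. Then the Jacobian determinant of $h\circ\pi$ is not identically zero.
\end{prop}

\noindent{\it Proof.} By analytic continuation, the Zariski closure of the image is stable under monodromy. So it is stable under $G^{\mathrm{ad}}$, which proves (a).

Suppose that (b) fails. By (a) we can choose a Hodge generic point $s'$ near $s$ such that $h$ is submersive at $\pi(s')$. The fibre of $h\circ\pi$ through $s'$ has positive dimension. Let $Z\subset\check D$ be the closure of the component through $\pi(s')$ of the fibre of $h$; it has codimension $n$.

Apply the theorem to $\mathcal V=S\times Z$. We find that $s'$ lies on an irreducible subvariety $Y\subset S$ of positive dimension whose local period images are not Zariski dense in $\check D$. By the argument for (a), the algebraic monodromy group of $Y$ is a proper subgroup of $G^{\mathrm{ad}}$.

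By Andr\'e's theorem (\cite{An1}, Thm.~1), this subgroup is normal in the generic Mumford--Tate group of $Y$. As $s'\in Y$, that group is the generic Mumford--Tate group of $S$, which contains $G^{\mathrm{ad}}$. So the subgroup is trivial by (AX1). Then the period map is locally constant on $Y$, contrary to (AX2). \hfill$\square$

\subsection{Transfer to large characteristic}

Let $C\geq1$ be an integer. Let $\kappa$ be an algebraically closed field over $\Lambda$ of characteristic greater than $C$ and $4m+2$, and let $x\in\cS(\kappa)$. Let $B_C$ be the local ring of $\cS_\kappa$ at $x$ modulo the $(C+1)$-st power of its maximal ideal. The connection identifies $M\otimes B_C$ with $M_x\otimes B_C$. So the Hodge filtration becomes a filtration $\F^\bullet_C$ of $M_x\otimes B_C$.

\begin{prop}\label{P5}
There exists $C$ such that, for all $\kappa$ and $x$ as above, the following two properties hold:

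\smallskip{\bf (a)} Let $M_x=\bigoplus\ft^i$ be a Lie algebra grading that splits the Hodge filtration, and put $\fn:=\ft^{<0}$. Let $b\in\exp(\ad\fn)(B_C)$ satisfy $b(x)=1$ and $\F_C^i=b^{-1}(\ft^{\geq i}\otimes B_C)$ for all $i$. Let $h:\fn\to\mathbb A^n_\kappa$ be a polynomial map of degree at most $m$ whose differential at $0$ is surjective. Then the Jacobian determinant of $h(\log b)$ is non-zero in $B_{C-1}$.

\smallskip{\bf (b)} Let $V_\bullet$ be an increasing filtration of $M_x$ such that $uV_\bullet$ is opposite to the Hodge filtration for some $u\in\Aut^0(M_x)(\kappa)$. Then each map $V_i\otimes B_C\to(M_x\otimes B_C)/\F_C^{i+1}$ has non-zero determinant.
\end{prop}

\noindent{\it Proof.} Suppose not. Then one of the two properties has a counterexample for infinitely many $C$. Take the ultraproduct of these counterexamples with respect to a non-principal ultrafilter.

The ultraproduct of the fields is a field of characteristic $0$ containing $E$. The data $x$, $(\ft^i)$, $h$, $V_\bullet$ and $u$ are points of schemes of finite type over $\Lambda$, so they define data of the same kind over this field. The truncated series $b$ define a formal series, coefficient by coefficient. Each Taylor coefficient of the relations that we assumed is a polynomial equation over $\Lambda\otimes\Q$ in finitely many of these quantities, and it holds in all but finitely many counterexamples. So we obtain a counterexample in which $B_C$ is replaced by the full formal power series ring.

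This counterexample is defined over a countable extension of $E$, which we embed in $\C$ over $E$. The formal Hodge filtration is then the Taylor series of $\pi$ at a point of $S(\C)$.

In case (a), the map $\xi\mapsto\exp(-\ad\xi)(\ft^{\geq\bullet})$ is an open immersion $\fn\to\check D$. In this chart $\log b$ is the Taylor series of $\pi$. As $h$ is dominant, we contradict Proposition~\ref{P4}~(b).

In case (b), the filtrations opposite to $V_\bullet$ form a non-empty Zariski open subset of $\check D$, which the image of $\pi$ avoids. This contradicts Proposition~\ref{P4}~(a). \hfill$\square$

\subsection{Level at least three}

The next lemma is the algebraic fact behind \cite{BKU}, Thm.~3.3. We include a proof for completeness.

\begin{lemma}\label{L5}
Assume $m\geq3$. Let $\h\subset\g_s$ be a $\Q$-subalgebra such that $\h_\C$ contains $\g_s^{-i}$ for all $i\geq2$. Then $\h=\g_s$.
\end{lemma}

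\noindent{\it Proof.} Near $s$ we can write $\pi=\nu\cdot\pi(s)$, with $\nu$ valued in $\exp(\ad\g_s^{<0})$ and $\nu(s)=1$. By Griffiths transversality, $\nu^{-1}d\nu$ takes values in $\g_s^{-1}$. So Proposition~\ref{P4}~(a) shows that $\g_s^{-1}$ generates $\g_s^{<0}$.

Hence some simple factor $\fs$ of $\g_{s,\C}$ has $\fs^3\neq0$. Moreover, for a system of positive roots compatible with the grading, the simple roots of $\fs$ have degree $0$ or $1$. We have $\fs^1=\bigoplus_\alpha\fs^1_\alpha$, where $\alpha$ runs through the simple roots of degree $1$ and $\fs^1_\alpha$ is the irreducible $\fs^0$-module spanned by the root spaces of degree $1$ that involve $\alpha$.

Let $\mathfrak k$ be the subalgebra generated by the $\fs^i$ with $|i|\geq2$. By complex conjugation, $\mathfrak k\subset\h_\C$. It is normalized by $\fs^0$, and its set of roots is stable under negation. As $[\fs^{-1},\fs^{-2}]=\fs^{-3}\neq0$, invariance of the Killing form gives $[\fs^3,\fs^{-2}]\neq0$. So $\mathfrak k$ contains some $\fs^1_\alpha$.

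Let $\alpha'$ be another simple root of degree $1$, joined to $\alpha$ in the Dynkin diagram by a path whose interior nodes have degree $0$. Let $\beta$ be the sum of $\alpha$ and these interior nodes. Then $\beta$ is a root of $\fs^1_\alpha$, and $\beta+\alpha'$ is a root of degree $2$. So $\alpha'$ is a root of $\mathfrak k$, and $\fs^1_{\alpha'}\subset\mathfrak k$.

As the Dynkin diagram is connected, $\mathfrak k$ contains $\fs^1$ and $\fs^{-1}$. Therefore $\mathfrak k=\fs$. The largest ideal of $\g_s$ contained in $\h$ is thus non-zero, and (AX1) gives $\h=\g_s$. \hfill$\square$

\end{document}
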